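\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Exotic diffeomorphisms of homotopy K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A diffeomorphism is exotic if it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. We show that a smooth manifold homeomorphic to the K3 surface can have exotic diffeomorphisms, and arbitrarily many of them: for every $r$ there is an irreducible symplectic homotopy K3 surface whose smooth Torelli group surjects onto $\Z_2^r$. The proof applies the Abbondandolo--Rot invariant of Fredholm maps of index one to the Seiberg--Witten equations on the mapping torus of a free involution. It shows that the isotopy class of the involution remembers certain Seiberg--Witten invariants of the quotient modulo four.
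\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a closed, oriented and simply connected smooth four-manifold. Its smooth Torelli group $\cI(X)$ consists of the isotopy classes of orientation preserving diffeomorphisms that act trivially on $H^2(X;\Z)$. All these diffeomorphisms are topologically isotopic to the identity, see \cite{Qu,GGHKP}, so the non-trivial elements of $\cI(X)$ are the exotic diffeomorphisms of $X$. The manifold $X$ is called irreducible if in each decomposition as a connected sum one summand is a homotopy sphere. A homotopy K3 surface is a smooth manifold homeomorphic to the K3 surface.

The first exotic diffeomorphisms were found by Ruberman \cite{Ru} on connected sums, and Kronheimer and Mrowka \cite{KM} later found one on $K3\#K3$. Irreducible examples are recent. They were discovered by Baraglia and Konno \cite{BK24}, and further ones were given by Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM} and by Konno \cite{Ko}. The closed irreducible manifolds with exotic diffeomorphisms in these papers are spin and have signature divisible by $32$. The smallest ones are homeomorphic to the elliptic surface $E(4)$, which has $b^+=7$ and $b_2=46$. The condition on the signature is built into the method, and it excludes homotopy K3 surfaces. The Torelli group of the K3 surface itself is conjectured to be trivial, see the discussion in \cite{Cha}. To our knowledge, it has been open whether any smooth structure on the underlying topological manifold admits an exotic diffeomorphism. Our main result answers this question.

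\begin{mainthm}\label{main}
For every $r\geq 1$ there are infinitely many pairwise non-diffeomorphic irreducible symplectic homotopy K3 surfaces $X$ such that $\cI(X)$ surjects onto $\Z_2^r$.
\end{mainthm}

The same holds in the homeomorphism type of every elliptic surface $E(2n)$, and in some non-spin homeomorphism types, see Theorem \ref{general} and Example \ref{examples}. We do not decide the conjecture for the standard K3 surface, from which our manifolds differ by their Seiberg--Witten invariants.

Our tool comes from the work of Abbondandolo and Rot \cite{AR} on proper Fredholm maps of index one. A regular fiber of such a map is a finite union of circles. Under a spin assumption, they give each circle a weight $\sigma\in\Z_2$, which records how the differential along it links the set of non-surjective operators. They prove that the parity $\tau$ of the number of circles of weight zero is a cobordism invariant. We apply this count to the Seiberg--Witten equations on the fibers of a mapping torus. Assume that $b^+(X)\equiv 3 \bmod 4$, and let $\fs$ be a spin$^c$ structure of expected dimension zero whose invariant $\SW_X(\fs)$ is \emph{even}. Then we obtain a homomorphism $\tau_{\fs}$ into $\Z_2$. It is defined on the isotopy classes of diffeomorphisms that preserve the orientation, the structure $\fs$ and the orientation of a maximal positive subspace $H^+$ of $H^2(X;\R)$.

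The homomorphism $\tau_\fs$ is a form of the families Bauer--Furuta invariant, and closely related bordism classes of moduli spaces appear in \cite{Sa,KM,KLMM,BT,Ko}. The benefit of the description from \cite{AR} is that it can be evaluated one circle at a time. For an involution, each circle comes either from a fixed solution or from a pair of exchanged solutions, and its weight can be found by linear algebra. This leads to the following formula.

Let $Y$ be a closed oriented four-manifold with $\pi_1(Y)=\Z_2$ and $b^+(Y)=2m-1$. Denote by $\kappa$ the non-zero torsion element of $H^2(Y;\Z)$. For a spin$^c$ structure $\ft$ on $Y$ of expected dimension zero, set
\[
D_Y(\ft):=\SW_Y(\ft)+(-1)^m\,\SW_Y(\ft+\kappa).
\]
The two terms are taken with the same orientation of $H^+$ and, if $m=1$, in the same chamber.

\begin{mainthm}\label{modfour}
Let $X$ be the universal cover of $Y$, let $\iota$ be the covering involution, and let $\fs$ be the pull-back of $\ft$. Then $D_Y(\ft)\equiv\SW_X(\fs)\bmod 2$. If these numbers are even, then
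\[
D_Y(\ft)\equiv \SW_X(\fs)+2\,\tau_{\fs}(\iota) \mod 4 .
\]
\end{mainthm}

The congruence modulo two is known, compare \cite{RW,Sz}. The congruence modulo four gives an obstruction to the existence of an isotopy between two free involutions.

Here is the simplest case of our construction. The K3 surface has a free involution that preserves an elliptic fibration and turns its base by the angle $\pi$. Exactly two fibers are invariant. Let $X$ be obtained by Fintushel--Stern knot surgery \cite{FS} along two suitably framed fibers, using the $(2,1)$-cable of the trefoil both times. The choice of the two fibers does not affect $X$. If we choose two fibers that are exchanged, we get a free involution $\iota_0$ of $X$. If we choose the two invariant fibers, we get a free involution $\iota_1$ with the same action on cohomology. The Seiberg--Witten series of the two quotients are obtained from that of the Enriques surface by multiplication by
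\[
v^2-1+v^{-2}\qquad\mbox{and}\qquad (v-1+v^{-1})^2=v^2-2v+3-2v^{-1}+v^{-2},
\]
where $v$ stands for the class of a regular fiber. The coefficients of $v$ are even and differ modulo four. Theorem \ref{modfour} then implies that $\iota_0\iota_1$ is exotic.

\medskip

Section \ref{linsec} collects the linear algebra that we need. In Section \ref{tausec} we adapt the invariant $\tau$ to domains that fiber over the circle, and in Section \ref{invsec} we compute it for involutions. In Section \ref{swsec} we pass to the Seiberg--Witten equations and prove Theorem \ref{modfour}. The manifolds and their involutions are built in Section \ref{modelsec}, and Theorem \ref{main} is proved in Section \ref{proofsec}.

\section{A few facts about linear maps of index one}\label{linsec}

Fix $n\geq 2$. The linear maps $\R^{n+1}\to\R^n$ whose cokernel has dimension $j$ form a submanifold of codimension $j(j+1)$. Consider a family $A$ of linear maps that is parametrized by a compact surface and is surjective along the boundary. After a small perturbation, $A$ meets the stratum $j=1$ transversally in finitely many points and misses the strata $j\geq 2$. The parity $\eta(A)\in\Z_2$ of the number of these points is a homotopy invariant. The basic example of a transverse intersection is the family
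\begin{equation}\label{basic}
(v_1,\dots,v_{n+1})\mapsto (av_1+bv_2,v_3,\dots,v_{n+1}),\qquad (a,b)\in\R^2,
\end{equation}
at $(a,b)=(0,0)$. The space of surjective maps is homotopy equivalent to $\mathrm{SO}(n+1)$, so it is connected and has fundamental group $\Z_2$. By (\ref{basic}), a loop in this space is non-trivial if and only if the disks that span it have $\eta=1$. See \cite[Section 1]{AR} for the corresponding facts about Fredholm operators.

Now let $E_0$ and $E_1$ be real vector bundles of ranks $n+1$ and $n$ over a connected manifold $M$. We denote by $\Hom^0(E_0,E_1)\to M$ the bundle of surjective linear maps.

\begin{definition}
A spin structure on $(E_0,E_1)$ is a class $\theta\in H^1(\Hom^0(E_0,E_1);\Z_2)$ whose restriction to a fiber is non-zero.
\end{definition}

\begin{lemma}\label{spin}
\begin{enumerate}[(i)]
\item For every vector bundle $G$, the map $A\mapsto A\oplus\id_G$ pulls spin structures on $(E_0\oplus G,E_1\oplus G)$ back to spin structures on $(E_0,E_1)$.
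\item Any two spin structures differ by the pull-back of a class in $H^1(M;\Z_2)$.
\item If $w_1$ and $w_2$ of the virtual bundle $E_0-E_1$ vanish, then a spin structure exists.
\item Let $\theta$ be a spin structure, let $\Sigma$ be a compact surface, and let $A:\Sigma\to\Hom(E_0,E_1)$ map $\partial\Sigma$ into $\Hom^0(E_0,E_1)$. Then $\theta(A|_{\partial\Sigma})=\eta(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) holds because adding an identity block preserves the form of (\ref{basic}). Statement (ii) follows from the exact sequence
\[
H^1(M;\Z_2)\to H^1(\Hom^0(E_0,E_1);\Z_2)\to H^1(\mathrm{SO}(n+1);\Z_2)\to H^2(M;\Z_2),
\]
whose last arrow is the transgression.

To prove (iii), we use (i) with $G=E_1$ and reduce to the case of oriented bundles with equal $w_2$. In the universal case over $\mathrm{BSO}(n+1)\times\mathrm{BSO}(n)$, a surjection identifies $E_0$ with $E_1\oplus\R$, and $\Hom^0(E_0,E_1)$ has the homotopy type of $\mathrm{BSO}(n)$. This space is simply connected, so the generator has a non-zero transgression. This class vanishes on the total space, so it equals $w_2(E_0)+w_2(E_1)$. Naturality gives (iii).

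For (iv), we make $A$ transverse and remove from $\Sigma$ a small disk around each point where it is not surjective. Then $A|_{\partial\Sigma}$ is homologous modulo two to the union of the small boundary circles. Each of them is homotopic to the non-trivial loop in a fiber.
\end{proof}

\section{The invariant $\tau$}\label{tausec}

In \cite{AR} the domain is simply connected, and the weights are defined by means of spanning disks. Our circles will wind around a mapping torus, so we use spin structures instead.

\begin{definition}
Let $S$ be a compact connected manifold, possibly with boundary. A problem over $S$ consists of:
\begin{enumerate}[(a)]
\item a smooth fiber bundle $M\to S$ whose fiber $B$ is a simply connected manifold without boundary of dimension at least two;
\item a vector bundle $E\to M$ of rank $\dim B$ such that $w_1(TM-E)$ and $w_2(TM-E)$ vanish;
\item a smooth section $s$ of $E$ whose zero set is compact.
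\end{enumerate}
The problem is even if the restriction of $s$ to a fiber, once made transverse to zero, has an even number of zeros.
\end{definition}

All perturbations of sections are understood to have compact support. Consider an even problem over $S^1$ whose section is transverse to zero, and choose a spin structure $\theta$ on $(TM,E)$. Along each circle $C\subset s^{-1}(0)$ the differential $ds$ is a loop in $\Hom^0(TM,E)$.

\begin{definition}
The weight of $C$ is $\sigma(C):=\theta(ds|_C)\in\Z_2$. We denote by $\tau(s)\in\Z_2$ the parity of the number of circles of weight zero.
\end{definition}

The number $\tau(s)$ does not depend on $\theta$. Indeed, $H^1(M;\Z_2)$ is generated by the class coming from $S^1$. By Lemma \ref{spin} (ii), a change of $\theta$ adds to $\tau(s)$ the degree modulo two of $s^{-1}(0)\to S^1$, which vanishes for an even problem.

The proof of the next result follows the proof of cobordism invariance in \cite[Section 3]{AR}.

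\begin{proposition}\label{cobordism}
Let $(M,E,s)$ be an even problem over a surface $S$ with boundary circles $S_1,\dots,S_k$. Assume that its restrictions $s_1,\dots,s_k$ over these circles are transverse to zero. Then $\tau(s_1)+\dots+\tau(s_k)=0$.
\end{proposition}

\begin{proof}
After a perturbation away from $\partial M$, the set $\Sigma:=s^{-1}(0)$ is a compact surface that meets $\partial M$ transversally. It is orientable because $w_1(TM-E)=0$. Choose an outward pointing vector field along $\partial M$ that is tangent to $\Sigma$ along $\partial\Sigma$, and use it to write $TM|_{\partial M}=T\partial M\oplus\R$. By Lemma \ref{spin}, the pair $(TM,E\oplus\R)$ has a spin structure $\theta$, and $\theta$ induces a spin structure on $(T\partial M,E)$ over each $S_i$. We compute the weights with these.

Write $TM|_\Sigma=T\Sigma\oplus N$, with $N\subset T\partial M$ along $\partial\Sigma$. Let $\mu:\Sigma\to(-\infty,0]$ be a Morse function having $\partial\Sigma=\mu^{-1}(0)$ as a regular level, and set
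\[
A:=ds|_N\oplus d\mu: N\oplus T\Sigma\to E\oplus\R .
\]
The first block is invertible. So $A$ fails to be surjective exactly at the critical points of $\mu$, and there it is transverse by (\ref{basic}). Along $\partial\Sigma$, the map $A$ is the direct sum of $ds_i$ and a positive scalar. By Lemma \ref{spin} (iv),
\[
\sum_{C\subset\partial\Sigma}\sigma(C)=\eta(A)=\chi(\Sigma)\mod 2 .
\]
The Euler characteristic of a compact orientable surface has the parity of the number of boundary circles. Hence an even number of these circles have weight zero.
\end{proof}

Taking $S$ to be an annulus, we see that $\tau$ is invariant under homotopies of sections with compact zero set. Therefore, it is defined for all even problems over $S^1$, transverse or not.

\section{The mapping torus of an involution}\label{invsec}

Let $S$ be a point, a circle, or a compact connected orientable surface with non-empty boundary. For $i=0,1$, let $V_i$ be a Hermitian and $U_i$ a Euclidean vector bundle over $S$, and set $W_i:=V_i\oplus U_i$. The group $\T$ of unit complex numbers acts by multiplication on $V_i$ and trivially on $U_i$. We assume that the real rank of $W_0$ exceeds that of $W_1$ by one. Let $\B\subset W_0$ be the bundle of closed balls of some radius.

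\begin{definition}
An admissible map is a smooth, fiber preserving and $\T$-equivariant map $\psi:\B\to W_1$ that has no zeros on the boundary spheres and no zeros in $U_0$. A stabilization of $\psi$ is the restriction of $\psi\oplus\id_G$ to the balls of the same radius in $W_0\oplus G$, where $G$ is the sum of a Hermitian and a Euclidean bundle.
\end{definition}

We stabilize so that all ranks are large. Let $\widetilde M$ be the complement of $U_0$ in the bundle of open balls. Then $\psi$ descends to a section $s$ of
\[
E:=\widetilde M\times_{\T}W_1\longrightarrow M:=\widetilde M/\T
\]
with compact zero set. The fiber $B$ of $M$ is homotopy equivalent to a complex projective space. If $H\to M$ is the line bundle associated with $\widetilde M$, then
\[
TM-E=(V_0-V_1)\otimes H+(U_0-U_1)+TS-\R .
\]
Complex bundles and orientable real bundles over $S$ are trivial. Therefore, $(M,E,s)$ is a problem over $S$ provided that
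\begin{equation}\label{spincond}
\mathrm{rank}_{\C}(V_0-V_1)\mbox{ is even}\quad\mbox{and}\quad U_0-U_1\mbox{ is orientable.}
\end{equation}
The first condition is the spin condition of \cite{AR}. If $S=S^1$ and the problem is even, we set $\tau(\psi):=\tau(s)$. A stabilization keeps the zero set and adds an identity block to $ds$, so it does not change $\tau(\psi)$, by Lemma \ref{spin} (i).

If $S$ is a point and $U_0-U_1$ is oriented, any admissible map has a degree $\deg\psi\in\Z$, the signed number of zeros of a transverse perturbation of $s$. The sign of the zero represented by $x\in\widetilde M$ is that of the isomorphism $W_0\to\R\oplus W_1$, $w\mapsto(\langle\xi_x,w\rangle,d\psi_x w)$. Here $\xi$ generates the action of $\T$, and the $V_i$ have their complex orientations.

For the rest of this section $S$ is a point. Let $\iota$ be a linear isometric involution of the four spaces $V_i$, $U_i$, complex linear on the $V_i$, that commutes with $\psi$. Denote its eigenspaces by $V_i^\pm$ and $U_i^\pm$, and assume that
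\begin{equation}\label{dims}
\dim_\C V_0^\pm-\dim_\C V_1^\pm=m,\qquad \dim U_1^+-\dim U_0^+=2m-1,\qquad \dim U_1^--\dim U_0^-=2m .
\end{equation}
Restricting $\psi$ to the fixed spaces of $\iota$ and of $(-1)\cdot\iota$, where $-1\in\T$, gives two admissible maps
\[
\psi_\pm:\B\cap(V_0^\pm\oplus U_0^+)\to V_1^\pm\oplus U_1^+ .
\]
We compute their degrees with the same orientation of $U_0^+-U_1^+$. Moreover, $\psi$ induces an admissible map $\psi_\iota$ over $S^1$ between the mapping tori of $\iota$, and this map satisfies (\ref{spincond}).

\begin{proposition}\label{local}
The integer $\deg\psi+\deg\psi_++(-1)^m\deg\psi_-$ is even. If $\deg\psi$ is even, this integer is congruent to $2\tau(\psi_\iota)$ modulo four.
\end{proposition}

\begin{proof}
After a stabilization, all the eigenspaces are non-zero and $U_0^-$, $U_1^-$ have even dimension. We choose orthogonal complex structures on these two spaces and orient them accordingly. This fixes the sign of $\deg\psi$, on which the statement does not depend.

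\medskip

\noindent\emph{Step 1: The zeros.} The fixed set of $\iota$ in $B$ has two components $B_+$ and $B_-$, which come from the domains of $\psi_+$ and $\psi_-$. At a point of $B_\pm$, the $(-1)$-eigenspaces of $\iota$ in $TB$ and $E$ are
\[
N_0^\pm=V_0^\mp\oplus U_0^-\qquad\mbox{and}\qquad N_1^\pm=V_1^\mp\oplus U_1^- .
\]
They have the same dimension by (\ref{dims}). We can therefore make all zeros of $s$ non-degenerate by an $\iota$-equivariant perturbation. First we make the restrictions to $B_\pm$ transverse to zero in the fixed part of $E$. Next we add, near each of the finitely many fixed zeros, a cut-off linear map $N_0^\pm\to N_1^\pm$ that makes the normal derivative invertible. The remaining zeros form a compact subset of the part of $B$ where $\iota$ acts freely, and there we perturb in the quotient.

At a fixed zero $z$, the differential splits into a fixed and a normal block. The sign of $z$ is the product $\epsilon^{\mathrm{fix}}(z)\epsilon^{\mathrm{nor}}(z)$, where $\epsilon^{\mathrm{fix}}(z)$ is its sign as a zero of $\psi_\pm$ and $\epsilon^{\mathrm{nor}}(z)$ is the sign of the normal block. The two points of a free orbit have the same sign. Set $e(z):=1$ on $B_+$ and $e(z):=(-1)^m$ on $B_-$. Then
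\[
\deg\psi+\deg\psi_++(-1)^m\deg\psi_-=\sum_{\mathrm{free\ orbits}}\pm2\;+\sum_{z\ \mathrm{fixed}}\epsilon^{\mathrm{fix}}(z)\bigl(\epsilon^{\mathrm{nor}}(z)+e(z)\bigr).
\]
This number is even, and one half of it has the parity of
\begin{equation}\label{count}
\#\{\mbox{free orbits of zeros}\}+\#\{\mbox{fixed zeros }z\mbox{ with }\epsilon^{\mathrm{nor}}(z)=e(z)\}.
\end{equation}
In the mapping torus, each fixed zero gives a short circle, which covers $S^1$ once. Each free orbit gives a long circle, which covers $S^1$ twice. We will find a spin structure for which (\ref{count}) is the number of circles of weight zero.

\medskip

\noindent\emph{Step 2: The spin structure.} Let $P:=\Hom^0(TB\oplus\R,E)\to B$, with $\iota$ acting trivially on the summand $\R$, which stands for the direction of $S^1$. The bundle of surjective maps for the problem $\psi_\iota$ is the mapping torus
\[
P_\iota=\bigl([0,1]\times P\bigr)/\bigl((1,p)\sim(0,\iota p)\bigr).
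\]
Let $\rho_\phi$ act as $e^{i\phi}$ on the spaces $V_i^-$, $U_i^-$ and as the identity on $V_i^+$, $U_i^+$. This circle action commutes with $\T$, so it induces actions on $B$, $E$ and $P$, and $\rho_\pi=\iota$. It need not preserve $s$. By Lemma \ref{spin} (iii) there is a spin structure $\theta_0$ on $P$. Let $\theta$ be its pull-back by the map
\[
P_\iota\to P,\qquad (t,p)\mapsto\rho_{\pi t}\,p .
\]
If $z$ is a zero and $p=(ds_z,0)$, the weight of the circle through $z$ is the value of $\theta_0$ on the loop $\phi\mapsto\rho_\phi p$. Here $\phi$ runs over $[0,\pi]$ for a short circle and over $[0,2\pi]$ for a long one.

\medskip

\noindent\emph{Step 3: The short circles.} For any $p\in P$ fixed by $\iota$, let $\sigma(p)$ be the value of $\theta_0$ on the loop $\rho_\phi p$, $\phi\in[0,\pi]$. This function is locally constant. A fixed point $p$ over $z\in B_\pm$ consists of a surjection of index one between the fixed parts and an isomorphism $p^{\mathrm{nor}}:N_0^\pm\to N_1^\pm$. So the fixed set of $P$ has two components over each of $B_+$ and $B_-$, and they are distinguished by the sign of $p^{\mathrm{nor}}$.

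We claim that $\sigma=0$ on the component where this sign is $e(z)$. Over $B_+$, the action $\rho_\phi$ is trivial on the fixed parts and equals $e^{i\phi}$ on $N_i^+$. If $p^{\mathrm{nor}}$ is complex linear, then its sign is $1$ and the loop is constant. Over $B_-$, we may compose $\rho_\phi$ with $e^{-i\phi}\in\T$ without changing its action on $P$. The composition is trivial on $V_i^-\oplus U_i^+$, equals $e^{-i\phi}$ on $V_i^+$, and equals $e^{i\phi}$ on $U_i^-$. So the loop is constant if $p^{\mathrm{nor}}$ becomes complex linear when the complex structures of $U_0^-$ and $U_1^-$ are reversed. The complex dimensions of these two spaces differ by $m$, so such a $p^{\mathrm{nor}}$ has sign $(-1)^m$. This proves the claim.

Next we show that $\sigma=1$ on the other component. Take a fixed point $p$ over $z$ that vanishes on the summand $\R$, and choose bases in which $p^{\mathrm{nor}}$ is the identity. Let $a$ be the first coordinate on $N_0^\pm$ and $b$ the coordinate on $\R$. For $(t,\lambda)\in[0,1]\times[-1,1]$, define $A_{t,\lambda}$ by replacing the first $N_1^\pm$-component of $p$ by
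\[
\lambda a+\cos(\pi t)\,b .
\]
Since $\iota A_{1,\lambda}=A_{0,\lambda}$, this is a family over an annulus in the mapping torus. It is surjective except at $(\frac12,0)$, where it is transverse by (\ref{basic}). Scaling the cosine to zero deforms its boundary circles, through surjective maps, into the loops defined by fixed points in the two components. By Lemma \ref{spin} (iv), their weights differ. Hence the short circle through $z$ has weight zero if and only if $\epsilon^{\mathrm{nor}}(z)=e(z)$.

\medskip

\noindent\emph{Step 4: The long circles.} The space $P$ is connected, so all the loops $\rho_\phi p$, $\phi\in[0,2\pi]$, are homotopic. In Step 3 we found constant ones. Thus every long circle has weight zero, and (\ref{count}) is the number of circles of weight zero.
\end{proof}

\section{The Seiberg--Witten equations on mapping tori}\label{swsec}

We recall the facts about finite dimensional approximation that we need. They are due to Bauer and Furuta \cite{BF}; see \cite[Section 2]{BK22} for families and chambers.

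Let $X$ be a closed oriented four-manifold with $b_1=0$ and $b^+\geq1$. Let $\fs$ be a spin$^c$ structure of expected dimension zero, which means that $c_1(\fs)^2=2\chi(X)+3\,\mathrm{sign}(X)$. Equivalently, the Dirac operator has complex index $(b^++1)/2$. A parameter consists of a metric, a reference spin$^c$ connection and a self-dual two-form such that the perturbed Seiberg--Witten equations have no reducible solution. The space of parameters has the homotopy type of the unit sphere in $H^+$.

Consider a bundle over $S$ with fiber $(X,\fs)$, equipped with a spin$^c$ structure on its vertical tangent bundle and with a family of parameters. In Coulomb gauge, the equations define a $\T$-equivariant map $l+c$ between Hilbert bundles, where $l$ is linear and Fredholm and $c$ is compact. Let $W_1$ be an invariant subbundle of finite rank of the target that is transverse to the image of $l$, and set $W_0:=l^{-1}(W_1)$. We use the following facts.
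\begin{enumerate}[(a)]
\item If the radius of $\B\subset W_0$ is large and $W_1$ is then taken large enough, $\psi:=(l+\mathrm{pr}_{W_1}c)|_\B$ is an admissible map. The virtual bundle $V_0-V_1$ is the index bundle of the Dirac operators, and $U_1-U_0$ is the bundle $H^+$.
\item Up to stabilization and homotopy through admissible maps, $\psi$ does not depend on these two choices. The construction commutes with restriction to $\partial S$.
\item If $S$ is a point, $W_1$ can be taken to be the sum of the eigenspaces of $ll^*$ below a large bound. In this case $\deg\psi=\SW_X(\fs)$, up to a universal sign convention. If $b^+=1$, the chamber is the one that contains the parameter.
\end{enumerate}

Now assume that $X$ is simply connected, that $b^+(X)\equiv3\bmod4$ and that $\SW_X(\fs)$ is even. Let $G(X,\fs)$ be the group of diffeomorphisms that preserve the orientation of $X$, the isomorphism class of $\fs$ and the orientation of $H^+$. Given $f\in G(X,\fs)$, lift it to the spin$^c$ structure, form the mapping torus and choose a family of parameters. The resulting admissible map $\psi$ over $S^1$ satisfies (\ref{spincond}) by (a), and it defines an even problem by (c). We set
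\[
\tau_\fs(f):=\tau(\psi).
\]

\begin{proposition}\label{hom}
The number $\tau_\fs(f)$ depends only on $\fs$ and on the isotopy class of $f$. The map $\tau_\fs:G(X,\fs)\to\Z_2$ is a homomorphism.
\end{proposition}

\begin{proof}
By (b), the choice of the approximation does not matter. The gauge group of $X$ is connected, so any two lifts of $f$ are homotopic. Hence the mapping tori of two isotopic diffeomorphisms, with arbitrary lifts, bound a spin$^c$ family over an annulus. Similarly, the mapping tori of $f$, $g$ and $fg$ bound a spin$^c$ family over a pair of pants. Since $b^+\geq3$, the space of parameters is simply connected, so any families of parameters over the boundary extend over these surfaces. In both cases $H^+$ is orientable, so we obtain an even problem, and Proposition \ref{cobordism} applies.
\end{proof}

In particular, $\tau_\fs$ defines a homomorphism on $\cI(X)$. By its construction, it is natural with respect to orientation preserving diffeomorphisms between four-manifolds.

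\begin{proof}[Proof of Theorem \ref{modfour}]
The Euler characteristic and the signature are multiplicative under coverings. So $b^+(X)=4m-1$ and $\fs$ has expected dimension zero. The eigenspaces of $\iota$ on $H^+$ for the eigenvalues $1$ and $-1$ have dimensions $2m-1$ and $2m$. In particular, $\iota\in G(X,\fs)$.

Choose a parameter for $(Y,\ft)$ in the given chamber. The absence of reducible solutions means that a certain harmonic self-dual form is non-zero, so the parameter pulls back to a parameter for $(X,\fs)$. The involution $\iota$ acts on forms and spinors, and it commutes with $l$ and $c$. The invariant forms and spinors are those of $(Y,\ft)$. The anti-invariant spinors are those of $(Y,\ft+\kappa)$, because $\kappa$ is the first Chern class of the flat complex line bundle associated with the covering.

Choose $W_1$ as in (c). Then $\psi$ commutes with $\iota$. If the radius and the eigenvalue bound are large enough, $\psi_+$ and $\psi_-$ are approximations for $(Y,\ft)$ and $(Y,\ft+\kappa)$ in the same chamber, and $\psi_\iota$ is an approximation for the mapping torus of $\iota$. Both Dirac operators on $Y$ have index $m$, so (\ref{dims}) holds. By (c) and Proposition \ref{local}, the integer $\SW_X(\fs)+D_Y(\ft)$ is even, and it is congruent to $2\tau_\fs(\iota)$ modulo four when $\SW_X(\fs)$ is even. The claim follows because an even integer is congruent to its negative modulo four.
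\end{proof}

\section{The models}\label{modelsec}

Let $K\subset S^3$ be a knot with exterior $E(K)$. We identify $\partial E(K)$ with $S^1\times\partial D^2$ so that the meridian is the first factor and the longitude is the second. This identification extends to a map $E(K)\to S^1\times D^2$ that induces an isomorphism in homology.

Given an embedding $\nu:S^1\times S^1\times D^2\to Y$ into a four-manifold, knot surgery replaces its image by $S^1\times E(K)$. We call the result $Y_K$. The above map induces a collapse map $Y_K\to Y$, by which we identify the integral cohomology rings of the two manifolds. If $Y$ and the core torus are symplectic and $K$ is fibered, then $Y_K$ is symplectic, whatever the framing of the torus is. Indeed, it is a symplectic sum of $Y$ with the product of $S^1$ and the zero surgery on $K$, see \cite{FS,Go}.

\begin{theorem}[\cite{FS,MT,Ta01}]\label{surgery}
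Let $Y$ be closed and oriented with $b_1=0$ and $b^+\geq1$. Assume that the class $\Theta\in H^2(Y;\Z)$ dual to the core torus is not torsion. Let $\sum_j a_jt^j$ be the symmetrized Alexander polynomial of $K$. There is an identification of the spin$^c$ structures of $Y$ and $Y_K$, compatible with $c_1$ and with the action of $H^2$, such that
\[
\SW_{Y_K}(\ft)=\sum_j a_j\,\SW_Y(\ft+j\Theta)
\]
up to an overall sign, for every $\ft$ of expected dimension zero with $c_1(\ft)\cdot\Theta=0$. If $b^+=1$, both sides are taken in the same chamber.
\end{theorem}

Fintushel and Stern proved this for simply connected manifolds. The form stated here is given by the gluing theorem along three-tori of \cite[Theorem 1.1 and Section 2]{Ta01}, which applies to one spin$^c$ structure at a time and allows $b^+=1$. It is combined with the result of \cite{MT} that the relative invariant of $S^1\times E(K)$ is the product of the Alexander polynomial and the relative invariant of $T^2\times D^2$. Knot surgery was used to construct exotic group actions in \cite{FSS}, in a way that differs from the one below.

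\medskip

We now fix a closed simply connected symplectic four-manifold $Z$ and a symplectic torus $T\subset Z$ with trivial normal bundle and simply connected complement. Let $Z^\circ$ be the complement of an open tubular neighborhood of $T$. Write $T^2=\R^2/\Z^2$ and $S^2=\C\cup\{\infty\}$, and consider the free symplectic involution
\[
\iota(x,y,z):=(x+\tfrac12,\,y,\,-z)
\]
of $T^2\times S^2$. Let $\Omega\subset S^2$ be the complement of two small opposite open disks centered at $\pm1$. We glue a copy of $Z^\circ$ to one boundary component of $T^2\times\Omega$ as in a fiber sum. We glue a second copy to the other component by the composition of the first gluing map with $\iota$. The result
\[
X_\emptyset:=Z^\circ\cup(T^2\times\Omega)\cup Z^\circ
\]
is a fiber sum of two copies of $Z$ along $T$, and $\iota$ extends to a free involution $\iota_\emptyset$ of it. The quotient $Y_\emptyset$ is a symplectic sum of $Z$ and $(T^2\times S^2)/\iota$. By \cite{Go}, both $Y_\emptyset$ and $X_\emptyset$ are symplectic, and so are the tori $T^2\times\{z\}$ away from the gluing region.

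For an orientation preserving embedding $d$ of the unit disk $D^2\subset\C$ into the interior of $\Omega$, set
\[
\nu_d(x,y,w):=\bigl(x,\,y,\,d(e^{2\pi ix}w)\bigr)\qquad\mbox{and}\qquad d^*(w):=-d(-w).
\]
The twist in the framing is there to ensure that
\begin{equation}\label{equivariance}
\iota\circ\nu_d=\nu_{d^*}\circ h,\qquad\mbox{where } h(x,y,w):=(x+\tfrac12,y,w).
\end{equation}
The point is that $h$ is also defined on $S^1\times E(K)$ for every knot $K$, as a free involution of the first factor.

A configuration $\cD$ is a finite set of such embeddings with disjoint images, each labeled by a knot, that is preserved together with its labels by $d\mapsto d^*$. Let $X_\cD$ be obtained from $X_\emptyset$ by the corresponding knot surgeries along the $\nu_d$. By (\ref{equivariance}), the maps $\iota_\emptyset$ and $h$ fit together to form a free involution $\iota_\cD$ of $X_\cD$. We denote the quotient by $Y_\cD$.

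\begin{lemma}\label{same}
\begin{enumerate}[(i)]
\item The manifold $X_\cD$ is simply connected and homeomorphic to $X_\emptyset$. Under the identification of the cohomology rings, $\iota_\cD$ acts as $\iota_\emptyset$.
\item If the same knots occur in $\cD$ and $\cD'$ with the same multiplicities, then there is a diffeomorphism $X_\cD\to X_{\cD'}$ that respects the identifications of the cohomology rings.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By van Kampen's theorem, $\pi_1(X_\cD)$ is generated by the fundamental groups of the pieces. The two copies of $Z^\circ$ kill $\pi_1(T^2)$ and the boundary circles of $\Omega$. The meridian of each knot is the $y$-circle, so all the knot groups are killed. In particular, so are the longitudes, which are the boundaries of the disks. Thus the fundamental group of the central piece is killed, and with it the first factors of the pieces $S^1\times E(K)$. This argument also covers $X_\emptyset$. The collapse map identifies the intersection forms, so the two manifolds are homeomorphic by \cite{Fr}. The last claim holds because the collapse map commutes with the involutions.

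(ii) The surface $\Omega$ is connected, so an isotopy supported in its interior moves the embeddings in $\cD$ to those in $\cD'$ and respects the labels. Let $g$ be its final map. Then $\id\times g$ extends to a diffeomorphism of $X_\emptyset$ that is isotopic to the identity and carries $\nu_d$ to $\nu_{g\circ d}$. Extending it by the identity of each piece $S^1\times E(K)$ gives a diffeomorphism that covers $\id\times g$ under the collapse maps.
\end{proof}

The quotients, on the other hand, depend on the position of the disks. Let $F\in H^2(Y_\emptyset;\Z)$ be dual to the image of $T^2\times\{z\}$, with $z\neq0,\infty$. This class is not torsion, since it is represented by a symplectic torus. A pair $d\neq d^*$ in $\cD$ contributes to $Y_\cD$ one knot surgery along a torus dual to $F$. For small $\epsilon$, the polar disks
\[
d_0(w):=\epsilon w\qquad\mbox{and}\qquad d_\infty(w):=1/(\epsilon w)
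\]
satisfy $d^*=d$. If one of them occurs in $\cD$ with label $K$, then $(S^1/h)\times S^1\times D^2$ is replaced by $(S^1/h)\times E(K)$ in the quotient. This is again a knot surgery with the knot $K$. Its core torus is covered twice by the nearby regular fibers, so the dual classes $F_0$ and $F_\infty$ satisfy
\begin{equation}\label{double}
2F_0=2F_\infty=F\qquad\mbox{in }H^2(Y_\emptyset;\Z).
\end{equation}

\section{Proof of the main theorem}\label{proofsec}

We prove the following more general statement, in which $Z$, $T$ and $X_\emptyset$ are as in the previous section.

\begin{theorem}\label{general}
For every $r\geq1$ there are infinitely many pairwise non-diffeomorphic symplectic four-manifolds $X$ that are homeomorphic to $X_\emptyset$ and whose Torelli group surjects onto $\Z_2^r$. If $Z\setminus T$ contains no symplectic sphere of square $-1$, these manifolds are irreducible.
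\end{theorem}

\begin{proof}
\emph{Step 1: The knots.} The manifold $Y_\emptyset$ is symplectic with fundamental group $\Z_2$, so $b^+(Y_\emptyset)$ is odd. Let $\ft_0$ be its canonical spin$^c$ structure and set $\ft_k:=\ft_0+kF$ for $k\in\Z$. We have $F^2=0$, and $c_1(\ft_0)\cdot F=0$ by the adjunction formula. So all the $\ft_k$ have expected dimension zero. Their pull-backs $\fs_k$ to $X_\emptyset$ are pairwise distinct. By \cite{Ta94}, $\SW_{X_\emptyset}(\fs_0)=\pm1$, and $X_\emptyset$ has only finitely many basic classes. By the first part of Theorem \ref{modfour}, there is an integer $L\geq1$ such that
\begin{equation}\label{odd}
D_{Y_\emptyset}(\ft_{jL})\mbox{ is odd}\quad\Longleftrightarrow\quad j=0 .
\end{equation}
Choose distinct odd primes $p_1,\dots,p_r$. The $(2,p_i)$ torus knot has Alexander polynomial
\[
\delta_i(v)=v^{-(p_i-1)/2}\,\frac{v^{p_i}+1}{v+1}.
\]
Its $(2L,1)$-cable $K_i$ is fibered and has Alexander polynomial $\delta_i(t^{2L})$.

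\medskip

\noindent\emph{Step 2: The diffeomorphisms.} Let $\cD_0$ consist of $r$ pairs $d\neq d^*$ away from the gluing region, the $i$-th pair being labeled by $K_i$. For $1\leq i\leq r$, let $\cD_i$ be obtained from $\cD_0$ by replacing the $i$-th pair by the two polar disks, both labeled by $K_i$. Set $X:=X_{\cD_0}$ and $Y_i:=Y_{\cD_i}$. The manifold $X$ is symplectic and homeomorphic to $X_\emptyset$.

By Lemma \ref{same}, we can identify each $X_{\cD_i}$ with $X$. In this way we obtain free involutions $\iota_0,\dots,\iota_r$ of $X$, with quotients $Y_0,\dots,Y_r$, that all act in the same way on cohomology. Therefore,
\[
f_i:=\iota_0\iota_i\in\cI(X),\qquad 1\leq i\leq r .
\]
A spin$^c$ structure on $X$ is determined by its first Chern class. So the structures $\ft_k$ on the different quotients $Y_i$ all pull back to the same structure on $X$, which we again call $\fs_k$.

\medskip

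\noindent\emph{Step 3: The invariants.} Consider the symmetric Laurent polynomials
\[
Q_0(v):=\prod_{k=1}^r\delta_k(v^2),\qquad Q_i(v):=\delta_i(v)^2\prod_{k\neq i}\delta_k(v^2),
\]
and denote the coefficient of $v^j$ in $Q_i$ by $q_{i,j}$. Let $v$ stand for the shift by $LF$. By Theorem \ref{surgery}, a surgery with $K_k$ along a regular fiber multiplies the Seiberg--Witten series by $\delta_k(v^2)$. By (\ref{double}), a surgery with $K_i$ along either polar torus multiplies it by $\delta_i(v)$. Hence
\begin{equation}\label{Dformula}
D_{Y_i}(\ft_{jL})=\pm\sum_{l}q_{i,l}\,D_{Y_\emptyset}(\ft_{(j-l)L}),\qquad 0\leq i\leq r .
\end{equation}
Together with (\ref{odd}) and the first part of Theorem \ref{modfour}, this gives
\begin{equation}\label{parity}
\SW_X(\fs_{jL})\equiv q_{0,j}\mod 2 .
\end{equation}
Only even powers of $v$ occur in $Q_0$. So for every odd $j$ the number $\SW_X(\fs_{jL})$ is even, and the homomorphism $\tau_j:=\tau_{\fs_{jL}}$ is defined.

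Fix an odd $j$. By Proposition \ref{hom} and the second part of Theorem \ref{modfour},
\[
2\tau_j(f_i)\equiv D_{Y_i}(\ft_{jL})-D_{Y_0}(\ft_{jL})\mod 4 .
\]
Both terms on the right are even, so the signs in (\ref{Dformula}) can be ignored. Since $\delta_i(v)^2\equiv\delta_i(v^2)$ modulo two, all the differences $q_{i,l}-q_{0,l}$ are even. From (\ref{Dformula}) and (\ref{odd}) we get
\[
2\tau_j(f_i)\equiv\sum_l(q_{i,l}-q_{0,l})\,D_{Y_\emptyset}(\ft_{(j-l)L})\equiv q_{i,j}-q_{0,j}=q_{i,j}\mod 4 .
\]
Write $\delta_i=\delta_i^{\mathrm{ev}}+\delta_i^{\mathrm{odd}}$, separating the even and the odd powers of $v$. The odd part of $\delta_i^2$ is $2\delta_i^{\mathrm{ev}}\delta_i^{\mathrm{odd}}$, and we conclude that
\begin{equation}\label{series}
R_i(v):=\sum_{j\ \mathrm{odd}}\tau_j(f_i)\,v^j=\delta_i^{\mathrm{ev}}(v)\,\delta_i^{\mathrm{odd}}(v)\prod_{k\neq i}\delta_k(v)^2\qquad\mbox{in }\Z_2[v,v^{-1}].
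\end{equation}

\medskip

\noindent\emph{Step 4: Independence.} In an algebraic closure of the field $\Z_2$, the roots of $\delta_k$ are the primitive $p_k$-th roots of unity, and they are simple. Let $\zeta$ be a root of $\delta_i$. By (\ref{series}), $R_k(\zeta)=0$ for $k\neq i$. In characteristic two we have $\delta_i^{\mathrm{odd}}(v)=v\,\delta_i'(v)$, and hence
\[
\delta_i^{\mathrm{ev}}(\zeta)=\delta_i^{\mathrm{odd}}(\zeta)=\zeta\,\delta_i'(\zeta)\neq0 .
\]
Moreover, $\delta_k(\zeta)\neq0$ for $k\neq i$, so $R_i(\zeta)\neq0$. It follows that $R_1,\dots,R_r$ are linearly independent over $\Z_2$. Thus there are odd integers $j_1,\dots,j_r$ such that the matrix $(\tau_{j_k}(f_i))$ is invertible, and
\[
(\tau_{j_1},\dots,\tau_{j_r}):\cI(X)\to\Z_2^r
\]
is surjective.

\medskip

\noindent\emph{Step 5: The remaining claims.} The polynomial $Q_0$ is monic of degree $g:=\sum_k(p_k-1)$. By (\ref{parity}), the classes $c_1(\fs_{gL})$ and $c_1(\fs_{-gL})$ are basic classes of $X$. Their difference is non-zero and divisible by $g$. A given manifold has finitely many basic classes, so it arises for only finitely many values of $g$. Varying the primes gives infinitely many diffeomorphism types.

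By Usher's theorem \cite{Us}, a symplectic sum along tori is minimal if the complements of the tori contain no symplectic spheres of square $-1$ and neither summand is a sphere bundle with the torus as a section. Under our assumption, this applies to the sum $X_\emptyset$ of two copies of $Z$. It then applies to each knot surgery, whose second summand is aspherical. So $X$ is minimal, and minimal simply connected symplectic four-manifolds are irreducible by \cite{HK}.
\end{proof}

\begin{example}\label{examples}
Let $Z=E(n)$ with $n\geq1$, and let $T$ be a regular fiber, glued so as to preserve the fibrations. Then $X_\emptyset=E(2n)$. A symplectic sphere of square $-1$ has intersection number $-1$ with the canonical class $(n-2)[T]$, so it cannot miss $T$. Therefore, both parts of Theorem \ref{general} apply.

For a non-spin example, let $Z$ be the minimal surface $E(3)$, seen as the fiber sum of $E(2)$ and $E(1)$, and let $T$ be a rim torus that is disjoint from a section. It meets an embedded sphere transversally in one point, so it is homologically essential and has simply connected complement. Being Lagrangian, it becomes symplectic after a small perturbation of the symplectic form, see \cite{Go}. The section gives a class of square $-3$ in $X_\emptyset$, so Theorem \ref{general} produces irreducible non-spin manifolds with exotic diffeomorphisms.
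\end{example}

Theorem \ref{main} is the case $Z=E(1)$ of Theorem \ref{general}, in which $X_\emptyset$ is the K3 surface and $Y_\emptyset$ is the Enriques surface.

\end{document}
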